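\documentclass[reqno,twoside,11pt]{amsart}
\usepackage{amsmath, amsfonts, amssymb, amsthm}

\newcommand{\sym}{\mathrm{sym}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cM}{\mathcal{M}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}
\title[Flexibility beyond the exponent $1/2$]
{The Monge-Amp\`ere system and isometric immersions in codimension
below the dimension: flexibility beyond the exponent $1/2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that in every dimension $d\geq 5$ the Monge-Amp\`ere system is flexible in
$\cC^{1,\alpha}$ for some $\alpha>1/2$ in codimension $k=d-1$, and also in every codimension
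$k\geq d-d^{2/3}/5$. The same holds for isometric immersions of contractible $d$-dimensional
domains into $\R^{d+k}$. Earlier constructions passed the exponent $1/2$ only in codimension
quadratic in $d$, and for $k<d$ they gave exponents below $1/(d+2)$. As an application, flat tori
of large dimension $d$ have $\cC^{1,\alpha}$ isometric embeddings into $\R^{2d-1}$ with
$\alpha>1/2$, although they have no $\cC^2$ isometric immersions there.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the H\"older regularity that convex integration can reach for the
Monge-Amp\`ere system, when the codimension $k$ is smaller than the dimension $d$:
\begin{equation}\label{MA}
\begin{split}
& \mathfrak{Det}\,\nabla^2 v= F \quad \mbox{ in }\;\omega\subset\R^d, \qquad v:\omega\to\R^k,\\
& \mbox{where }\; (\mathfrak{Det}\,\nabla^2 v)_{ij,st} =
\langle \partial_{is}v, \partial_{jt}v\rangle - \langle\partial_{it} v,\partial_{js}v\rangle.
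\end{split}
\end{equation}
We treat together with it the system of isometric immersions of a Riemannian metric $g$:
\begin{equation}\label{II}
(\nabla f)^T\nabla f = g \quad\mbox{ in }\;\omega, \qquad f:\omega\to \R^{d+k}.
\end{equation}
For the metrics $\Id_d+2\epsilon^2A$ and the maps $(id+\epsilon^2w,\epsilon v)$, the terms of
order $\epsilon^2$ in (\ref{II}) give:
\begin{equation}\label{VK}
\frac{1}{2}(\nabla v)^T\nabla v + \sym \nabla w = A\quad\mbox{ in }\;\omega,
\qquad v:\omega\to \R^k, \quad w:\omega\to\R^d.
\end{equation}
The operator $\mathfrak{C}^2(A)_{ij,st}=\partial_{is}A_{jt}+\partial_{jt}A_{is}-
\partial_{it}A_{js}-\partial_{js}A_{it}$ annihilates symmetric gradients and turns
(\ref{VK}) into (\ref{MA}) with $F=-\mathfrak{C}^2(A)$. A field $v\in\cC^1$ is called a weak
solution of (\ref{MA}) if $-\mathfrak{C}^2(\frac12(\nabla v)^T\nabla v)=F$ in the sense of
distributions, see \cite{lew_conv}.

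\medskip

\noindent Nash \cite{Nash} and Kuiper \cite{Kuiper} proved that strictly short immersions are
uniform limits of $\cC^1$ solutions of (\ref{II}). One says that a system is flexible up to
$\cC^{1,\alpha_0}$ if such approximation holds in $\cC^{1,\alpha}$ for all $\alpha<\alpha_0$.
For $k=1$, the known values of $\alpha_0$ are:
$$\frac1{1+d+d^2}\;\mbox{ in \cite{CDS}},\qquad \frac1{1+d^2-d}\;\mbox{ in \cite{CHI2}},\qquad
\frac1{2d-1}\;\mbox{ in \cite{In}},$$
while the study of (\ref{MA}) began in \cite{LP} and reached $1/3$ for $d=2$ in \cite{CHI}.
For general $k$, the exponent $1/(1+d(d+1)/k)$ is due to \cite{lew_conv, LL}. For $k=d$,
see \cite{CS, Zhao}, where $1/(d+2)$ and $1/(d+1)$ are obtained in general dimension. Exponents
above $1/2$ go back to K\"all\'en \cite{Kallen}, in large codimension. For $d=2$, Lewicka
\cite{lew2} proved flexibility of (\ref{VK}) up to $\cC^{1,1}$ when $k\geq4$, which was
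lowered to $k=2$ in \cite{IL2}. For general $d$, the same is known when $k\geq d(d-1)/2+1$,
by \cite{CHIL}. To our knowledge, no exponent above $1/2$ has been obtained in smaller
codimension, compare the tables in \cite{IL}.

\smallskip

\noindent The range $k<d$ is of particular interest, because smooth solutions meet an
obstruction there. By Tompkins' theorem \cite{Tompkins}, no closed flat $d$-manifold has a
$\cC^2$ isometric immersion into $\R^{2d-1}$. The exponent $1/2$ is also distinguished. Above it
the Levi-Civita connection is induced by the ambient space \cite{DI, CI}, and it has
been suggested as the threshold between flexibility and rigidity \cite{Gromov, DI}.

\bigskip

\noindent Our main result is that flexibility extends past $1/2$ in codimensions below $d$:

\begin{theorem}\label{th_final}
Let $d\geq5$, and let the codimension $k$ and the exponent $\alpha>0$ satisfy one of:
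\begin{equation}\label{range}
\begin{array}{ll}
\displaystyle{\alpha<\frac12+\frac{2d-9}{8d^2+4d+6}} & \mbox{for }\; k\geq d-1,\vspace{2mm}\\
\displaystyle{\alpha<\frac12+\frac{1}{50d}} & \mbox{for }\; k\geq d-\frac15 d^{2/3}.
\end{array}
\end{equation}
Let $\omega\subset\R^d$ be open and bounded. Suppose that $v\in\cC^1(\bar\omega,\R^k)$,
$w\in\cC^1(\bar\omega,\R^d)$ and $A\in\cC^{2}(\bar\omega,\R^{d\times d}_\sym)$ are such that
$A-\big(\frac{1}{2}(\nabla v)^T\nabla v + \sym\nabla w\big)$ is positive definite on $\bar\omega$.
Then for every $\epsilon>0$ there are $\tilde v\in\cC^{1,\alpha}(\bar \omega,\R^k)$ and
$\tilde w\in\cC^{1,\alpha}(\bar\omega,\R^d)$ with:
$$\|\tilde v - v\|_0+\|\tilde w - w\|_0\leq \epsilon, \qquad
\frac{1}{2}(\nabla \tilde v)^T\nabla \tilde v + \sym\nabla\tilde w =A \quad \mbox{ in }\;\bar\omega.$$
The conclusion is also valid for any $d\geq2$ and $1\leq k<d$, in the range:
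\begin{equation}\label{range2}
\alpha<\frac{k}{2d-k}\;\;\mbox{ if } k\leq \frac d2,\qquad\quad
\alpha<\frac{4-q}{8+q}\;\;\mbox{ if } k>\frac d2, \;\mbox{ where }
q=\binom{2d-2k}{3}\Big/\binom d3.
\end{equation}
\end{theorem}

\noindent We call $\alpha$ \emph{admissible for} $(d,k)$ if it lies in one of these ranges.
Every smooth $v$ becomes a strict subsolution when paired with $w=-Cx$ for a large $C$, so we get:

\begin{corollary}\label{cor_MA}
Let $\omega\subset\R^d$ be open and bounded, let $F=-\mathfrak{C}^2(A)$ with
$A\in\cC^2(\bar\omega,\R^{d\times d}_\sym)$, and let $\alpha$ be admissible for $(d,k)$. Then
$\cC^{1,\alpha}(\bar\omega,\R^k)$ weak solutions of (\ref{MA}) are dense in $\cC^0(\bar\omega,\R^k)$.
\end{corollary}

\noindent The corresponding statement for isometric immersions is:

\begin{theorem}\label{th_II}
Let $\cM$ be a smooth compact $d$-dimensional submanifold of $\R^N$, with or without boundary,
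and let $g$ be any $\cC^2$ Riemannian metric on $\cM$. Let $f:\cM\to\R^{d+k}$ be a smooth,
strictly short immersion with trivial normal bundle, and let $\alpha$ be admissible for $(N,k)$.
Then $f$ is a uniform limit of $\cC^{1,\alpha}$ isometric immersions of $(\cM,g)$. These may be
taken to be embeddings if $f$ is an embedding.
\end{theorem}

\noindent For smooth contractible domains we take $N=d$, and the normal bundle is always trivial.
For tori and spheres we take $N=d+1$. In particular, every flat torus of dimension $d\geq31$
embeds isometrically into $\R^{2d-1}$ with regularity $\cC^{1,\alpha}$, for all
$\alpha<\frac12+\frac1{50(d+1)}$.

\smallskip

\noindent We do not claim that our exponents are optimal. The results do not decide whether $1/2$
is critical in codimension one, and for $d=3,4$ with $k=d-1$ we only reach the exponents below $1/2$.

\medskip

\noindent The proofs rest on two ``stage'' constructions. As in \cite{IL}, we formulate them
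for a defect field $D$ and arbitrary symmetric matrix fields $H=(H^1,\ldots,H^k)$ on $\R^d$, which
stand for Hessians or for second fundamental forms. An \emph{update by $k$ fields} consists of
$u:\R^d\to\R^k$, $w:\R^d\to\R^d$ and a constant matrix $Q\in\R^{d\times d}_\sym$. It replaces
$(D,H)$ with:
\begin{equation}\label{update}
\tilde D= D+Q-(\nabla u)^T\nabla u+2\sum_{a=1}^k u^aH^a-2\,\sym\nabla w,
\qquad \tilde H=H+\nabla^2u.
\end{equation}
We write $F=O(c;\mu)$ when $\|\nabla^{(n)}F\|_0\leq C_nc\mu^n$ for all $n\geq0$. The first
construction shows that $m$ fields cancel $m$ rows of the defect at a rate corresponding to an
exponent above $1/2$:

\begin{theorem}\label{thm_rows}
Let $d\geq2$, $1\leq m\leq d$, $\frac12\leq\alpha<\frac{d+1}{2d+1}$ and $\epsilon>0$. There is an
exponent $p$ such that for all $D,H^1,\ldots,H^m=O(1;1)$ and all large $\sigma$, there exists an
update by $m$ fields, with $Q$ independent of $D$ and $H$, satisfying:
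\begin{align}
& u,w,Q=O(\sigma^p;\sigma), \qquad \tilde H=O(\sigma^{1-\alpha};\sigma), \label{R1}\\
& \tilde D_{ij}=O(\sigma^{-2\alpha};\sigma) \quad\mbox{ whenever }\; \min\{i,j\}\leq m,\label{R2}\\
& \tilde D=O(\sigma^{\epsilon};\sigma),\qquad \nabla\tilde D=O(\sigma^\epsilon;\sigma).\label{R3}
\end{align}
\end{theorem}

\noindent The second construction cancels the whole defect, using fewer than $d$ fields:

\begin{theorem}\label{thm_stage}
Let $\alpha$ be admissible for $(d,k)$. Fix $c,\eta>0$ and constants $\{C_n\}_{n\geq0}$. There are
arbitrarily large $\tau$, and for each of them a constant $K$, with the following property. If:
$$D\geq c\,\Id_d, \qquad \|\nabla^{(n)}D\|_0+\|\nabla^{(n)}H\|_0\leq C_n\quad\mbox{ for all }\; n\geq0,$$
then there exists an update by $k$ fields with $Q=0$, such that:
$$\|u\|_2+\|w\|_2\leq K,\qquad \|\nabla^2u\|_0\leq\eta\,\tau^{1-\alpha},\qquad
\|\tilde D\|_0\leq\eta\,\tau^{-2\alpha}.$$
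\end{theorem}

\smallskip

\noindent Let us indicate why $1/2$ is a natural barrier, and how it is passed. When $k<d$, each
field must carry corrugations in many directions. Two such corrugations interact. After an
integration by parts, they leave an error whose size is the gradient of the defect divided by their
frequency, and which oscillates at that frequency. The gradient of the defect is thus
reproduced, whereas any exponent above $1/2$ requires it to decay. In Theorem \ref{thm_rows} the
corrugations that serve one row are added one at a time, with decreasing slopes and increasing
second derivatives. Each of these errors then gains the ratio of consecutive slopes, or of
consecutive second derivatives. The gain occurs once in a cycle of at most $d$ steps, which accounts
for an improvement of order $1/d$. Different rows are nested, each being treated at a much faster
pace than the next.

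\smallskip

\noindent To save codimension, we assign a block of the defect to fewer fields than it has rows,
and let it decay slightly more slowly. The block and the remaining rows create errors in each
other. The two processes can nevertheless run together, if the errors sent to the block are
cancelled only after a long delay. Rotating the roles of the coordinates then averages the two rates.

\smallskip

\noindent Several tools come from earlier work. The absorption of non-oscillating errors is
K\"all\'en's iteration \cite{Kallen}. The repeated integration by parts is due to Cao, Hirsch and
Inauen \cite{CHI2}, and cancelling the defect row by row follows \cite{CHI2, In}. Separate
frequencies for separate partial derivatives are used in \cite{CHI, lew2}, and a cyclic use of
codimensions in \cite{lew_conv}. The passage from (\ref{update}) to isometric immersions follows
the idea of Inauen and Lewicka \cite{IL}. We include its proof, because our stage does not have
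the exact form required there.

\smallskip

\noindent Section \ref{sec_step} contains the preparatory material. Theorems \ref{thm_rows} and
\ref{thm_stage} are proved in sections \ref{sec_rows} and \ref{sec_stage}. The Nash-Kuiper
iteration, which gives Theorems \ref{th_final} and \ref{th_II}, is carried out in section \ref{sec_NK}.

\subsection{Notation.}
Fields in $\cC^{n,\alpha}(\bar\omega)$ are restrictions of fields of that class on $\R^d$. The
norm in $\cC^n$ is $\|\cdot\|_n$. For vectors we write $\xi^2=\xi\otimes\xi$ and
$\xi\odot\zeta=\sym(\xi\otimes\zeta)$. In sections \ref{sec_step}--\ref{sec_stage} all fields are
smooth, are defined on $\R^d$, and may depend on a large parameter. The constants implied in a
conclusion, and the meaning of ``large'', depend only on the constants implied in the hypotheses
and on the fixed exponents. The exponents $p$ do not depend on the implied constants. Each
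construction there has a finite number of steps, fixed before the large parameter, so constants
may grow from one step to the next.

\section{Preparatory statements}\label{sec_step}

We begin with the standard mollification bounds, including the commutator estimate of \cite{CDS}:

\begin{lemma}\label{lem_moll}
Let $\phi_l$ be a radial, nonnegative mollifier supported in $B_l(0)$. For all $n\geq0$:
\begin{align*}
& \|\nabla^{(n)}(f\ast\phi_l)\|_{0} \leq C_nl^{-n}\|f\|_0,\qquad
\|f - f\ast\phi_l\|_0\leq C \min\big\{l\|\nabla f\|_0,\, l^2\|\nabla^{2}f\|_0\big\},\\
& \big\|\nabla^{(n)}\big((fg)\ast\phi_l - (f\ast\phi_l)(g\ast\phi_l)\big)\big\|_0
\leq C_n l^{2-n}\|\nabla f\|_{0}\|\nabla g\|_{0}.
\end{align*}
These bounds are local. Moreover, $((\nabla v)^T\nabla v)\ast\phi_l\geq
(\nabla v\ast\phi_l)^T(\nabla v\ast\phi_l)$ by Jensen's inequality.
\end{lemma}

\noindent Two properties of (\ref{update}) will be used throughout. First, $\tilde D-D$ does not
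depend on $D$. We may therefore design an update for one summand of the defect and carry the other
summands along. Second, an update $(u_1,w_1,Q_1)$ followed by an update $(u_2,w_2,Q_2)$ is the
single update:
\begin{equation}\label{compose}
u=u_1+u_2,\qquad w=w_1+w_2-(\nabla u_1)^Tu_2,\qquad Q=Q_1+Q_2.
\end{equation}
In particular, polynomial bounds such as the first one in (\ref{R1}) survive finitely many
compositions, with a larger $p$. The basic ``step'' is the following direct computation:

\begin{lemma}\label{lem_step}
Let $u=\frac{A(x)}{\lambda}\sin\phi$, where $\phi=\lambda\langle\xi,x\rangle$. Then:
\begin{align}
& (\nabla u)^2=\frac{A^2}{2}\xi^2-\nabla^2\Big(\frac{A^2\cos2\phi}{8\lambda^2}\Big)
+\frac{\cos2\phi}{8\lambda^2}\nabla^2(A^2)+\frac{\sin^2\phi}{\lambda^2}(\nabla A)^2,\label{step1}\\
& \nabla^2u=-\lambda A\sin\phi\;\xi^2+2\cos\phi\;\xi\odot\nabla A+\frac{\sin\phi}{\lambda}\nabla^2A.\label{step2}
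\end{align}
\end{lemma}

\noindent The second term on the right of (\ref{step1}) is a symmetric gradient, and is cancelled
by $w=\nabla\big(A^2\cos2\phi/(16\lambda^2)\big)$. The classical stage now reads:

\begin{lemma}\label{lem_Nash}
Let $D,H=O(1;1)$ with $D\geq c\,\Id_d$. There is an integer $n$, depending only on $d$, $c$ and
the bound on $\|D\|_0$, such that for all $\lambda\geq1$ some update by one field, with $Q=0$, satisfies:
$$u,w=O(1;\lambda^n),\qquad \tilde H=O(\lambda^n;\lambda^n),\qquad \tilde D=O(\lambda^{-1};\lambda^n).$$
\end{lemma}
\begin{proof}
Near a given positive definite matrix, every symmetric matrix is a combination of finitely many
fixed matrices $\xi^2$, with positive coefficients depending linearly on it. Glue these
decompositions by a partition of unity $\sum\chi^2=1$ on a compact set of matrices. This gives
$D=\frac12\sum_{j=1}^nA_j^2\xi_j^2$, with constant $\xi_j$ and $A_j=O(1;1)$. Add the corrugations
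of Lemma \ref{lem_step} successively, with amplitudes $A_j$ and frequencies $\lambda^j$. Before the
$j$-th one, the field $H$ is $O(\lambda^{j-1};\lambda^{j-1})$, so the new error is $O(\lambda^{-1};\lambda^j)$.
\end{proof}

\noindent Next, one field cancels one row to any order, at a small cost in frequency. This is a
variant of a construction in \cite{CHI2}:

\begin{lemma}\label{lem_row}
Let $d\geq2$, $M\geq1$ and $D,H=O(1;1)$. For all large $\nu$ there is an update by one field, with
$Q=O(\nu;1)$ independent of $D$ and $H$, such that:
$$u,w=O(1;\nu),\qquad \tilde H=O(\nu^2;\nu),\qquad \tilde D=O(\nu;\nu),\qquad
\tilde De_1=O(\nu^{-M};\nu).$$
\end{lemma}
\begin{proof}
Let $\zeta_1=e_1$ and $\zeta_j=e_1+e_j$ for $j\geq2$, so that $\zeta_j^2e_1=\zeta_j$. Expand a vector
field $\gamma=O(1;1)$ as $\gamma=\sum_jc_j(\gamma)\zeta_j$, and put:
$$Q=\nu\sum_{j=1}^d\zeta_j^2,\qquad A_j=\big(2\nu+2c_j(\gamma)\big)^{1/2},\qquad
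u=\sum_{j=1}^d\frac{A_j}{j\nu}\sin\big(j\nu\langle\zeta_j,x\rangle\big).$$
Then $(\nabla u)^2-2uH$ is the sum of the non-oscillating part:
$$P=Q+\sum_{j=1}^d\Big(c_j(\gamma)\zeta_j^2+\frac{(\nabla A_j)^2}{2j^2\nu^2}\Big),$$
and of finitely many terms $Fe^{i\nu\langle\xi,x\rangle}$. Here $F=O(\nu;1)$, and $\xi$ is a fixed
vector whose first component is a nonzero integer.

We have $(P-Q)e_1=\gamma+\mathcal{N}[\gamma]$, where
$\mathcal{N}[\gamma]=\sum_j\partial_1A_j\nabla A_j/(2j^2\nu^2)=O(\nu^{-2};1)$. If
$\gamma,\gamma'=O(1;1)$ and $\gamma-\gamma'=O(t;1)$, then
$\mathcal{N}[\gamma]-\mathcal{N}[\gamma']=O(t\nu^{-2};1)$. Define $\gamma_0=De_1$ and
$\gamma_{l+1}=De_1-\mathcal{N}[\gamma_l]$. Then $\gamma_l-\gamma_{l+1}=O(\nu^{-2l-2};1)$, and the choice
$\gamma=\gamma_M$ yields $(D+Q-P)e_1=O(\nu^{-M};1)$.

For an oscillating term, set $z=\xi_1^{-1}\big(Fe_1-\frac{F_{11}}{2\xi_1}\xi\big)$. Then
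$(F-2\xi\odot z)e_1=0$, and:
$$Fe^{i\nu\langle\xi,x\rangle}=2\,\sym\nabla\Big(\frac{z}{i\nu}e^{i\nu\langle\xi,x\rangle}\Big)
+(F-2\xi\odot z)e^{i\nu\langle\xi,x\rangle}-\frac{2\,\sym\nabla z}{i\nu}e^{i\nu\langle\xi,x\rangle}.$$
The last term has the original form, with a coefficient smaller by the factor $\nu$. We apply this
identity $M+1$ times, take real parts, and let $w$ cancel all the symmetric gradients produced.
\end{proof}

\section{A proof of Theorem \ref{thm_rows}}\label{sec_rows}

The proof is by induction on $m$. For $m=1$, apply Lemma \ref{lem_row} with
$\nu=\sigma^{\min\{\epsilon,1-\alpha\}/2}$ and a large $M$. We now assume the result for some
$m<d$, for all allowed $\alpha$ and $\epsilon$, and prove it for $m+1$.

\bigskip

{\bf 1. (Choosing the parameters)} Let $S=d-m$ and $L=S+2$. Fix
$\bar\alpha\in(\alpha,\frac{d+1}{2d+1})$. Since $S+1\leq d$, there is $\bar\epsilon\in(0,1)$ with:
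\begin{equation}\label{key}
\bar\epsilon+(S+1)(2\bar\alpha-1)\leq1-\bar\alpha.
\end{equation}
For a large $\Lambda$ and integer $i$, define:
$$b_i=\Lambda^{-\bar\alpha i},\qquad a_i=\Lambda^Lb_i,\qquad \lambda_i=\Lambda^{L+i},\qquad
G_i=\Lambda^{1-\bar\alpha}b_i^2\lambda_i.$$
The sequence $b_i^2\lambda_i$ decreases, while $a_i\lambda_i$ and $G_i/a_i$ increase, both with ratio
$\Lambda^{1-\bar\alpha}$. Consequently:
\begin{equation}\label{gain}
\frac{a_l\lambda_l}{a_i\lambda_i}\,G_i\leq b_i^2\lambda_i\quad\mbox{ and }\quad
\frac{a_i}{a_l}\,G_l\leq b_i^2\lambda_i\qquad\mbox{ for all }\; l<i.
\end{equation}
For a symmetric matrix $F$, let $F_U$ be its part in the first $m$ rows and columns. Let
$\mathcal{Z}$ be the space of symmetric matrices whose first $m+1$ rows vanish. Put
$\xi_0=e_{m+1}$ and $\xi_j=e_{m+1}+e_{m+1+j}$ for $0<j<S$. There are linear functionals $c_j$ such that:
\begin{equation}\label{split}
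F-F_U-\sum_{j=0}^{S-1}c_j(F)\xi_j^2\in\mathcal{Z}\qquad\mbox{ for all }\; F\in\R^{d\times d}_\sym.
\end{equation}
We extend $\xi_j$ and $c_j$ to all integers $j$, with period $S$.

\bigskip

{\bf 2. (Induction definition)} We perform rounds $i=0,\ldots,J-1$, with $J$ to be fixed in step 5.
Each round adds one corrugation to the last field, and then updates the first $m$ fields. At the
start of round $i$, the defect will have the form:
\begin{equation}\label{form}
X_i+\sum_{l<i}E_l+\sum_{0\leq l<i}\big(Z_l-\gamma_l\xi_l^2\big),
\end{equation}
where $(E_l)_U=0$, where $Z_l$ takes values in $\mathcal{Z}$, and where:
\begin{align}
& X_i=O(b_i^2;\lambda_i),\qquad Z_l=O(a_l^2;\lambda_l),\label{I1}\\
& E_l=O(\Lambda^{\bar\epsilon}b_l^2;\lambda_{l+1}),\qquad
\nabla E_l=O(\Lambda^{\bar\epsilon}b_l^2\lambda_l;\lambda_{l+1}).\label{I2}
\end{align}
Moreover, the current $H^1,\ldots,H^m$ will be $O(b_i\lambda_i;\lambda_i)$. At $i=0$ all this holds with
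$X_0=D_U$, $E_{-2}=D-D_U$, and $E_l=0$ for the other negative $l$. In round $i$, we put:
$$\gamma_i=\sum_{l=i-S-1}^{i-2}c_i(E_l),\qquad A_i=\big(2a_i^2+2\gamma_i\big)^{1/2},\qquad
u_i=\frac{A_i}{\lambda_i}\sin\phi_i,\qquad \phi_i=\lambda_i\langle\xi_i,x\rangle.$$
Thus the $S$ coefficients of $E_l$ in (\ref{split}) are cancelled in the rounds $l+2,\ldots,l+S+1$.
By (\ref{I2}), (\ref{key}) and the choice of $L$:
\begin{equation}\label{gam}
\gamma_i=O(\Lambda^{-1}a_i^2;\lambda_{i-1}),\qquad \nabla\gamma_i=O(G_i;\lambda_{i-1}).
\end{equation}
Hence $A_i$ is well defined for large $\Lambda$. As $\nabla A_i=\nabla\gamma_i/A_i$, we obtain:
\begin{equation}\label{amp}
A_i=O(a_i;\lambda_{i-1}),\qquad \nabla A_i=O(G_i/a_i;\lambda_{i-1}).
\end{equation}

\bigskip

{\bf 3. (Adding one corrugation)} We update the last field by $u_i$, with the constant matrix
$a_i^2\xi_i^2$. We claim that, for a suitable $w$, the defect changes by:
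\begin{equation}\label{claim}
-\gamma_i\xi_i^2+R_i+Z_i,\qquad\mbox{where }\; R_i=O(b_i^2;\lambda_i),
\end{equation}
and where $Z_i=O(a_i^2;\lambda_i)$ takes values in $\mathcal{Z}$. By (\ref{step1}), (\ref{gam}),
(\ref{amp}) and $G_i\leq a_i^2\lambda_{i-1}$, the field
$a_i^2\xi_i^2-(\nabla u_i)^2+\gamma_i\xi_i^2$ is a symmetric gradient, up to an error:
$$O\big(G_i\lambda_{i-1}\lambda_i^{-2};\lambda_i\big)=O(b_i^2;\lambda_i).$$
It remains to treat $2u_i\big(H^{m+1}+\sum_{0\leq l<i}\nabla^2u_l\big)$, where $H^{m+1}=O(1;1)$ is
the initial field. The contribution of $H^{m+1}$ is $O(a_i/\lambda_i;\lambda_i)$, and
$a_i/\lambda_i\leq b_i^2$. By (\ref{step2}) and (\ref{amp}):
\begin{equation}\label{hess}
\nabla^2u_l=-\lambda_lA_l\sin\phi_l\;\xi_l^2+O(G_l/a_l;\lambda_l).
\end{equation}
The product of $u_i$ with the last term is $O(b_i^2;\lambda_i)$, by the second inequality in (\ref{gain}).
The product of $2u_i$ with the first term equals:
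$$B\big(\cos(\phi_i+\phi_l)-\cos(\phi_i-\phi_l)\big)\xi_l^2,\qquad\mbox{where }\;
B=\frac{\lambda_l}{\lambda_i}A_iA_l.$$
By (\ref{amp}) and both inequalities in (\ref{gain}):
\begin{equation}\label{Bbd}
B=O(a_i^2;\lambda_i),\qquad \nabla B=O(b_i^2\lambda_i;\lambda_i).
\end{equation}
Let $\psi=\phi_i\pm\phi_l$ and write $\nabla\psi=\kappa\xi$, with $\kappa=\lambda_i\pm\lambda_l$. Then
$\kappa$ is comparable to $\lambda_i$. The vector $\xi$ is bounded, and its first $m+1$ components
agree with those of $\xi_l$, so that $(\xi_l-\xi)^2\in\mathcal{Z}$. With $\zeta=2\xi_l-\xi$ we have
$\xi_l^2=(\xi_l-\xi)^2+\xi\odot\zeta$, and therefore:
$$B\cos\psi\;\xi_l^2=B\cos\psi\;(\xi_l-\xi)^2+\sym\nabla\Big(\frac{B\sin\psi}{\kappa}\,\zeta\Big)
-\frac{\sin\psi}{\kappa}\,\nabla B\odot\zeta.$$
We put the first term in $Z_i$, cancel the second by $w$, and put the third in $R_i$. The bounds
(\ref{Bbd}) prove (\ref{claim}).

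\bigskip

{\bf 4. (Updating the first $m$ fields)} Rescale $x$ by $\lambda_i$, the defect by $b_i^2$, and
$H^1,\ldots,H^m$ by $b_i\lambda_i$. Then apply the theorem for $m$, with the parameters
$(\bar\alpha,\bar\epsilon,\Lambda)$ in place of $(\alpha,\epsilon,\sigma)$, to the summand
$X_i+R_i=O(b_i^2;\lambda_i)$. Call the updated summand $T_i$, and set:
$$X_{i+1}=(T_i)_U,\qquad E_i=T_i-(T_i)_U.$$
After scaling back, (\ref{R2}) gives $X_{i+1}=O(b_{i+1}^2;\lambda_{i+1})$, and (\ref{R3}) gives
(\ref{I2}) for $l=i$. By (\ref{R1}), the new $H^1,\ldots,H^m$ are
$O(b_{i+1}\lambda_{i+1};\lambda_{i+1})$. This establishes (\ref{form})--(\ref{I2}) at $i+1$.

\bigskip

{\bf 5. (End of proof)} The final defect $\tilde D$ is (\ref{form}) with $i=J$. By (\ref{split}), it
differs from a $\mathcal{Z}$-valued field by $X_J$ and by the terms $c_j(E_l)\xi_j^2$ that have not
yet been cancelled. For these, $J-S-1\leq l<J$. Hence the first $m+1$ rows of $\tilde D$ are
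$O(a_J^2;\lambda_J)$. By (\ref{amp}), (\ref{hess}) and step 4, we have $\tilde H=O(a_J\lambda_J;\lambda_J)$.
Since $a_i$ and $a_i^2\lambda_i$ decrease, every term in (\ref{form}), as well as its gradient, is
$O(a_0^2\lambda_0;\lambda_J)=O(\Lambda^{3L};\lambda_J)$.

Fix $J$ so large that $L-\bar\alpha J\leq-\alpha(L+J)$ and $3L\leq\epsilon(L+J)$, and define $\Lambda$
by $\sigma=\lambda_J=\Lambda^{L+J}$. Then $a_J\leq\sigma^{-\alpha}$ and
$\Lambda^{3L}\leq\sigma^\epsilon$. This gives (\ref{R2}), (\ref{R3}) and the bound on $\tilde H$. The
polynomial bounds in (\ref{R1}) follow from (\ref{compose}). None of the constant matrices used
depends on $D$ or $H$. \qed

\section{A proof of Theorem \ref{thm_stage}}\label{sec_stage}

We now allow a different frequency in each coordinate direction. Let $\mu\in(0,\infty)^d$. For a
scalar, vector or matrix field $F$, with $s=0,1$ or $2$ indices, we write $F=\cO_\mu(c)$ if:
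$$|\partial_{j_1}\cdots\partial_{j_n}F_{i_1\ldots i_s}|\leq
C_n\,c\;\mu_{i_1}\cdots\mu_{i_s}\,\mu_{j_1}\cdots\mu_{j_n}\qquad\mbox{ for all }\; n\geq0.$$
Each $u^a$ is regarded as a scalar, and each $H^a$ as a matrix. Such a bound persists when the
$\mu_i$ are increased, and then $c$ may be divided by the factors gained at the indices
$i_1,\ldots,i_s$. For a symmetric set of entries $\cI\subset\{1,\ldots,d\}^2$, let $F_\cI$ be
$F$ with all other entries replaced by zero.

\begin{definition}\label{def_rate}
Let $r\in[\frac12,1]^d$. We say that \emph{$k$ fields reduce $\cI$ at rate $r$} if for every
$\epsilon>0$ there is an exponent $p$ with the following property. For all
$D,H^1,\ldots,H^k=O(1;1)$ and all large $\sigma$, there is an update by $k$ fields, with $Q$
independent of $D$ and $H$, such that for $\mu_i=\sigma^{r_i+\epsilon}$:
$$u,w,Q,\tilde D=\cO_\mu(\sigma^p),\qquad \tilde H=\cO_\mu(\sigma^{-1}),\qquad
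\tilde D_\cI=\cO_\mu(\sigma^{-2}).$$
\end{definition}

\noindent A constant rate $r$ corresponds to the H\"older exponent $1/r-1$, so our aim is $r<2/3$.
Formula (\ref{update}) is invariant under linear changes of variables, and under multiplying
$(u,H)$ by $h$ and $(w,Q,D)$ by $h^2$. The definition therefore applies to data
$D=\cO_{\mu}(h^2)$ and $H=\cO_{\mu}(h)$. For $\mu_i'=\sigma^{r_i+\epsilon}\mu_i$ and $h'=h/\sigma$, it
gives, after enlarging $p$:
\begin{equation}\label{scaled}
u=\cO_{\mu'}(\sigma^ph'),\qquad w,Q,\tilde D=\cO_{\mu'}(\sigma^ph'^2),\qquad
\tilde H=\cO_{\mu'}(h'),\qquad \tilde D_\cI=\cO_{\mu'}(h'^2).
\end{equation}
For $U\subset I\subset\{1,\ldots,d\}$, we denote by $[U,I]=(U\times I)\cup(I\times U)$ the rows $U$ of
the block $I\times I$.

\begin{lemma}\label{lem_rates}
\begin{itemize}
\item[(i)] The property in Definition \ref{def_rate} persists when $r$ or $k$ is increased, and when
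$\cI$ is decreased. If it holds for finitely many rates, then it holds for their arithmetic mean.
\item[(ii)] Zero fields reduce $I\times I$ at the rate equal to $1$ on $I$ and $\frac12$ off $I$.
\item[(iii)] One field reduces $[\{j\},I]$ at the constant rate $\frac12$.
\item[(iv)] $|U|$ fields reduce $[U,I]$ at the constant rate $\frac{2d+1}{3d+2}$.
\end{itemize}
\end{lemma}
\begin{proof}
Since $r_i\geq\frac12$, a field $H^a$ that is not updated is $\cO_\mu(\sigma^{-1})$. This gives the
monotonicity in (i). To average $n$ rates, use (\ref{scaled}) $n$ times with parameter
$\sigma^{1/n}$, each time on the $\cI$-part of the current defect. Statement (ii) is immediate, and
(iii) is Lemma \ref{lem_row} with $\nu=\sigma^\epsilon$. For (iv), take $\alpha$ close to
$\frac{d+1}{2d+1}$ and use Theorem \ref{thm_rows} with the parameter $\mu=\sigma^{1/(1+\alpha)}$. Note that
$\mu^{1-\alpha}=\sigma^{-1}\mu^2$ and $\mu^{-2\alpha}=\sigma^{-2}\mu^2$.
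\end{proof}

\noindent The next lemma runs two reductions together, using a delay:

\begin{lemma}\label{lem_join}
Let $I$ be the disjoint union of $U$ and $B$. Let $r$ be equal to $r_U$ on $U$ and to $r_B$ on $B$, where:
\begin{equation}\label{chain}
r_U+2r_B\geq2.
\end{equation}
If $k_1$ fields reduce $B\times B$ at rate $r$, and $k_2$ fields reduce $[U,I]$ at rate $r$, then
$k_1+k_2$ fields reduce $I\times I$ at rate $r$.
\end{lemma}
\begin{proof}
{\bf 1. (Two families of scales)} Fix $\epsilon>0$, and let $p\geq0$ be an exponent for which
(\ref{scaled}) holds in both reductions. Choose an integer $\Delta\geq1$ with $3\Delta\epsilon\geq2p$
and $\Delta r_U\geq p$. For a large $\lambda$, put:
$$\kappa=\lambda^{\Delta(r_U+\epsilon)},\qquad \rho=(\lambda^p/\kappa)^{1/2}\leq1,\qquad
h_j=\lambda^{-j},\qquad \hat h_j=\rho h_j,$$
$$\mu_i^j=\rho^{-1}\lambda^{j(r_i+\epsilon)},\qquad
\hat\mu_i^j=\kappa\mu_i^j\;\mbox{ for } i\in U,\qquad \hat\mu_i^j=\mu_i^j\;\mbox{ for } i\notin U.$$
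We will show that after $j$ rounds, the $I\times I$ part of the defect equals:
\begin{equation}\label{queue}
Y_j+X_j+\sum_{j-\Delta<l\leq j}E_l.
\end{equation}
Here $Y_j$ and $E_l$ have entries only in $B\times B$, $X_j$ has entries only in $[U,I]$, and:
$$Y_j=\cO_{\mu^j}(h_j^2),\qquad X_j=\cO_{\hat\mu^j}(\hat h_j^2),\qquad
E_l=\cO_{\hat\mu^l}(\lambda^p\hat h_l^2).$$
Moreover, the first $k_1$ fields $H^a$ will be $\cO_{\mu^j}(h_j)$, and the other $k_2$ will be
$\cO_{\hat\mu^j}(\hat h_j)$. This holds at $j=0$ with $E_l=0$ for $l\leq0$, since
$D,H=\cO_{\mu^0}(\rho^2)$.

\smallskip

{\bf 2. (One round)} Apply (\ref{scaled}), with parameter $\lambda$, to $Y_j$ and the first $k_1$
fields at the scale $(\mu^j,h_j)$. Apply it also to $X_j$ and the other $k_2$ fields at the scale
$(\hat\mu^j,\hat h_j)$. The fields $H^a$ then satisfy the required bounds. Calling the updated
summands $\tilde Y$ and $\tilde X$, we set:
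$$Y_{j+1}=\tilde Y_{B\times B}+E_{j+1-\Delta},\qquad X_{j+1}=\tilde X_{[U,I]}+\tilde Y_{[U,I]},\qquad
E_{j+1}=\tilde X_{B\times B}.$$
The bounds on $\tilde Y_{B\times B}$, $\tilde X_{[U,I]}$ and $E_{j+1}$ are contained in
(\ref{scaled}). Each entry of $\tilde Y_{[U,I]}$ has an index in $U$, so:
$$\tilde Y_{[U,I]}=\cO_{\hat\mu^{j+1}}(\kappa^{-1}\lambda^ph_{j+1}^2)=\cO_{\hat\mu^{j+1}}(\hat h_{j+1}^2).$$
Next, $\hat\mu^l\leq\mu^{l+\Delta}$ componentwise, and each entry of $E_l$ has both indices in $B$. Therefore:
$$E_l=\cO_{\mu^{l+\Delta}}\big(\lambda^{p-2\Delta(r_B+\epsilon)}\hat h_l^2\big)
=\cO_{\mu^{l+\Delta}}\big(\lambda^{2p-3\Delta\epsilon+\Delta(2-r_U-2r_B)}h_{l+\Delta}^2\big)
=\cO_{\mu^{l+\Delta}}(h_{l+\Delta}^2),$$
by (\ref{chain}) and the choice of $\Delta$. This proves (\ref{queue}) and its bounds at $j+1$.

\smallskip

{\bf 3. (End of proof)} Stop after $J$ rounds, and let $\sigma=\lambda^J$. All terms in
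(\ref{queue}) are $\cO_{\hat\mu^J}(\lambda^{p+2\Delta}\sigma^{-2})$, and
$\tilde H=\cO_{\hat\mu^J}(\sigma^{-1})$. Fix $J$ so large that
$\lambda^{p+\Delta}\hat\mu_i^J\leq\sigma^{r_i+2\epsilon}$ for all $i$. Together with (\ref{compose}),
this verifies Definition \ref{def_rate} with $2\epsilon$ in place of $\epsilon$.
\end{proof}

\bigskip

\noindent {\bf Proof of Theorem \ref{thm_stage}}

\smallskip

{\bf 1. (Blocks with fewer fields than rows)} For $0\leq k<n\leq d$, define:
$$\varphi(n,k)=1-\frac{k}{2n}\;\;\mbox{ if } k\leq\frac n2,\qquad\quad
\varphi(n,k)=\frac23+\frac1{12}\binom{2n-2k}{3}\Big/\binom n3\;\;\mbox{ if } k>\frac n2.$$
We claim that for $|I|=n$, $k$ fields reduce $I\times I$ at the rate $\varphi(n,k)$ on $I$ and
$\frac12$ off $I$. For $k=0$ this is Lemma \ref{lem_rates} (ii). Assume it for $(n,k)$, and let
$|I|=n+1$. For each $j\in I$, use Lemma \ref{lem_join} and Lemma \ref{lem_rates} (iii), with:
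$$U=\{j\},\qquad r_B=\varphi(n,k),\qquad r_U=\max\Big\{\frac12,\,2-2r_B\Big\}.$$
Averaging over $j$, we see that $k+1$ fields reduce $I\times I$ at the rate $(nr_B+r_U)/(n+1)$ on $I$.
This number is $\varphi(n+1,k+1)$. Indeed, for $k<n/2$ we have $r_U=\frac12$, and it equals
$1-\frac{k+1}{2(n+1)}$. For $k=n/2$ we have $r_B=\frac23+\frac1{12}$, and for $k\geq n/2$:
$$\frac{nr_B+r_U}{n+1}-\frac23=\frac{n-2}{n+1}\Big(r_B-\frac23\Big).$$
This proves the claim. The numbers $1/\varphi(d,k)-1$ are the bounds in (\ref{range2}).

\bigskip

{\bf 2. (Rates below $2/3$)} Let $d\geq5$ and $\theta=\frac1{6(3d+2)}$, so that
$\frac{2d+1}{3d+2}=\frac23-2\theta$. Suppose that the integers $1\leq s\leq n<d$ satisfy:
\begin{equation}\label{cond}
\varphi(n,n-s)\leq\frac23+\theta.
\end{equation}
Split $\{1,\ldots,d\}$ into $U$ and $B$, with $|B|=n$, and let $r_U=\frac23-2\theta$,
$r_B=\frac23+\theta$. Then (\ref{chain}) holds. By step 1, $n-s$ fields reduce $B\times B$ at this
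rate. By Lemma \ref{lem_rates} (iv), $d-n$ fields reduce the rows $U$ at this rate. We apply Lemma
\ref{lem_join} and average over the $d$ cyclic shifts of the coordinates. It follows that $d-s$
fields reduce all the entries, at the constant rate:
\begin{equation}\label{rate}
r=\frac23-\frac{2d-3n}{d}\,\theta.
\end{equation}
For $s=1$, take $n=3$. Then $\varphi(3,2)=\frac23$, and $1/r-1$ is the first bound in (\ref{range}).

For $1\leq s\leq d^{2/3}/5$, take $n=\lceil d/2\rceil$. Then $2s<n$, and (\ref{cond}) holds because:
$$\varphi(n,n-s)-\frac23\leq\frac1{12}\Big(\frac{2s}{n}\Big)^3\leq\frac{64}{12\cdot125\,d}\leq\theta.$$
Further, $2d-3n\geq(d-3)/2$ gives $r\leq\frac23-\frac1{102d}$, so that
$1/r-1\geq\frac12+\frac{9}{4\cdot102d}>\frac12+\frac1{50d}$. If $k\geq d$, the second bound in
(\ref{range}) follows by using (\ref{rate}) with $s=1$ and this same $n\geq3$.

\bigskip

{\bf 3. (Removing the constant matrix)} By steps 1 and 2, $k$ fields reduce all the entries at a
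constant rate $r<\frac1{1+\alpha}$. Fix $\epsilon$ with $\bar r=r+\epsilon<\frac1{1+\alpha}$. Let
$p\geq0$ be as in (\ref{scaled}) and put $M=p+1$. Let $n$ be the integer of Lemma \ref{lem_Nash} for
the bounds $c/2$ and $C_0+c$. For a large $\lambda$, define scales, equal in all directions, by:
$$\mu_j=\lambda^{2Mn+M+j\bar r},\qquad h_j=\lambda^{-M-j}/\mu_0.$$
Using (\ref{scaled}) $J$ times, with parameter $\lambda$ and from the scale $(\mu_0,h_0)$, involves a
total constant matrix $Q$ that does not depend on the data. Since $h_j\mu_j\leq\lambda^{-M}$, we have
$|Q|\leq C\lambda^{p-2M}\leq c/2$ for large $\lambda$.

We first apply Lemma \ref{lem_Nash}, with parameter $\lambda^{2M}$, to the defect $D-Q$ and the first
field. The new defect is $\cO_{\mu_0}(h_0^2)$, and the new $H$ is $\cO_{\mu_0}(h_0)$. We then perform
the $J$ updates above. The matrices $-Q$ and $Q$ cancel, so the result is an update of $(D,H)$
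without a constant term, for which:
$$\|\tilde D\|_0\leq Ch_J^2\mu_J^2\leq C\lambda^{-2J(1-\bar r)},\qquad
\|\nabla^2u\|_0\leq Ch_J\mu_J^2=C\lambda^{2Mn+J(2\bar r-1)}.$$
Put $\tau=\lambda^{J/(1+\alpha)}$, and fix $J$ with $J(\frac1{1+\alpha}-\bar r)\geq Mn+1$. The right hand
sides are then at most $C\lambda^{-2}\tau^{-2\alpha}$ and $C\lambda^{-2}\tau^{1-\alpha}$. It remains to
take $\lambda$ large. The norms $\|u\|_2$ and $\|w\|_2$ are bounded in terms of $\lambda$ and the given
constants. \qed

\section{A proof of Theorems \ref{th_final} and \ref{th_II}}\label{sec_NK}

Fix an admissible $\bar\alpha\in(\alpha,1)$. With $\tau$ given by Theorem \ref{thm_stage} for
$\bar\alpha$, put:
$$\delta_q=\delta_0\tau^{-\bar\alpha q},\qquad l_q=l_0\tau^{-q},\qquad M_q=\delta_q/l_q.$$
We take $\tau^{-2\bar\alpha}\leq\frac14$, $\delta_0\leq1$ and $M_0\geq1$. After rescaling, that theorem
says that the bounds:
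\begin{equation}\label{in}
D\geq c\,\delta_q^2\,\Id,\qquad \|\nabla^{(n)}D\|_0\leq C_n\delta_q^2l_q^{-n},\qquad
\|\nabla^{(n)}H\|_0\leq C_nM_ql_q^{-n}
\end{equation}
yield an update with $Q=0$ such that, for $n=0,1,2$:
\begin{equation}\label{out}
\begin{split}
& \|\tilde D\|_0\leq\eta\,\delta_{q+1}^2,\qquad \|\nabla^2u\|_0\leq\eta M_{q+1},\\
& \|\nabla^{(n)}u\|_0\leq K\delta_ql_q^{1-n},\qquad \|\nabla^{(n)}w\|_0\leq K\delta_q^2l_q^{1-n}.
\end{split}
\end{equation}
It is enough to know (\ref{in}) on the $l_q$-neighbourhood of a set. Indeed, we may replace $D$ and
$H$ with $\chi D+(1-\chi)\delta_q^2\Id$ and $\chi H$, for a cut-off $\chi$ varying at scale $l_q$. The
parameters are chosen in the order: $c$ and $C_n$, then $\eta$, then $\tau$ and $K$, then
$\delta_0$, then the initial fields, and finally a small $l_0$.

\bigskip

\noindent {\bf Proof of Theorem \ref{th_final}}

\smallskip

{\bf 1. (Preparing the data)} By \cite[Theorem 1.1]{lew_conv}, for any $d$ and $k$, a $\cC^1$ strict
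subsolution of (\ref{VK}) on a bounded domain, with H\"older continuous $A$, is a uniform limit of
$\cC^1$ solutions. Apply this on a neighbourhood of $\bar\omega$ to $A-\frac12\delta_0^2\Id_d$, with
$\delta_0$ small, and mollify the solution. We get smooth $v_0,w_0$, within $\epsilon/2$ of $v,w$, such
that for $q=0$:
\begin{equation}\label{indVK}
\begin{split}
& \mathcal{E}_q=2A-(\nabla v_q)^T\nabla v_q-2\,\sym\nabla w_q-\delta_q^2\Id_d
\quad\mbox{ satisfies }\quad |\mathcal{E}_q|\leq\frac14\delta_q^2,\\
& |\nabla^2v_q|\leq M_q\qquad\mbox{ on }\;\omega_q=\omega+B_{\varrho_q}(0).
\end{split}
\end{equation}
Here $|\mathcal{E}_q|$ is the operator norm, $\varrho_0>0$ is small, and
$\varrho_{q+1}=\varrho_q-2l_q$. We take $l_0$ so small that $\varrho_q\geq\varrho_0/2$ for all $q$, and
that $M_0\geq\|\nabla^2v_0\|_0+\|\nabla^2w_0\|_0$.

\bigskip

{\bf 2. (Induction on stages)} Assume (\ref{indVK}), and let bars denote convolution with
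$\phi_{l_q}$. Put $H=\nabla^2\bar v_q$ and:
\begin{equation*}
\begin{split}
D&=2\bar A-(\nabla\bar v_q)^T\nabla\bar v_q-2\,\sym\nabla\bar w_q-\delta_{q+1}^2\Id_d\\
&=(\delta_q^2-\delta_{q+1}^2)\Id_d+\bar{\mathcal{E}}_q+
\big(\overline{(\nabla v_q)^T\nabla v_q}-(\nabla\bar v_q)^T\nabla\bar v_q\big).
\end{split}
\end{equation*}
By Lemma \ref{lem_moll}, (\ref{in}) holds with $c=\frac12$ and with $C_n$ depending only on $n,d,k$.
Take $u,w$ from (\ref{out}), with $\eta=\frac18$, and define on $\omega_{q+1}$:
$$v_{q+1}=\bar v_q+u,\qquad w_{q+1}=\bar w_q+w-(\nabla\bar v_q)^Tu.$$
Then $\mathcal{E}_{q+1}=\tilde D+2(A-\bar A)$. The last term is at most $Cl_q^2\|A\|_2$, which is below
$\frac18\delta_{q+1}^2$ for all $q$ when $l_0$ is small. Also,
$|\nabla^2v_{q+1}|\leq M_q+\eta M_{q+1}\leq M_{q+1}$ for large $\tau$. This proves (\ref{indVK}) at $q+1$.

\bigskip

{\bf 3. (End of proof)} Let $K'$ denote constants independent of $q$ and $l_0$. By (\ref{out}) and
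Lemma \ref{lem_moll}, on $\omega_{q+1}$:
\begin{equation}\label{incr}
|\nabla^{(n)}(v_{q+1}-v_q)|\leq K'\delta_ql_q^{1-n}\qquad\mbox{ for }\; n=0,1,2.
\end{equation}
In particular, $\nabla v_q$ stays bounded. Hence
$\sup|\nabla^2w_{q+1}|\leq\sup|\nabla^2w_q|+K'M_q$, so that $|\nabla^2w_q|\leq K'M_q$. It follows that
(\ref{incr}) holds for $w_{q+1}-w_q$ as well. By interpolation, the $\cC^{1,\alpha}(\bar\omega)$ norms
of both increments are bounded by a constant multiple of $\delta_ql_q^{-\alpha}$, which is summable
because $\alpha<\bar\alpha$. The limits $\tilde v,\tilde w$ solve (\ref{VK}), by (\ref{indVK}). They
are within $K'l_0\leq\epsilon/2$ of $v_0,w_0$. \qed

\bigskip

\noindent {\bf Proof of Theorem \ref{th_II}}

\smallskip

\noindent We use Theorem \ref{thm_stage} on $\R^N$ and restrict its output to $\cM$. Constants $C$
depend only on $\cM$, $g$, $k$ and the order of differentiation. Constants $K'$ may also depend on $K$.

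\smallskip

{\bf 1. (Preparing the data)} Enlarge $\cM$ to a $d$-dimensional submanifold $\hat\cM$ without
boundary, and extend $g$. Let $\pi$ be the nearest point projection onto $\hat\cM$, defined near
$\cM$. The tensor $g^\perp=\sum_i\big(d(x-\pi(x))_i\big)^2$ vanishes on $T\hat\cM$, and
$\pi^*g+g^\perp$ is positive definite near $\cM$. Below, $df^2$ is the metric induced by $f$.

Take $\delta_0$ so small that $f$ is strictly short for $(1-\delta_0^2)g$. By the Nash-Kuiper
theorem (\cite{Nash, Kuiper}, \cite[Chapter 21]{EM}), $f$ is uniformly approximated by $\cC^1$
isometric immersions of this metric, which are regularly homotopic to $f$, and which are embeddings
if $f$ is one. Smoothing one of them and extending it slightly, we get $f_0$ with a smooth
orthonormal normal frame $\nu_0$, such that for $q=0$:
\begin{equation}\label{indII}
\begin{split}
& \mathcal{E}_q=(1-\delta_q^2)g-df_q^2\quad\mbox{ satisfies }\quad
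-\frac14\delta_q^2g\leq\mathcal{E}_q\leq\frac14\delta_q^2g,\\
& |\nabla^2f_q|\leq M_q,\qquad |df_q-df_0|\leq K'\sum_{j<q}\delta_j\qquad\mbox{ on }\;\cM_q.
\end{split}
\end{equation}
Here $\cM_q$ is the $\varrho_q$-neighbourhood of $\cM$ in $\hat\cM$, and
$\varrho_{q+1}=\varrho_q-Cl_q$. We take $l_0$ so small that $\varrho_q\geq\varrho_0/2$ for all $q$, and
that $M_0\geq\|f_0\|_2+\|\nu_0\|_1$.

\bigskip

{\bf 2. (Applying the stage)} Assume (\ref{indII}), and write $\delta,l,M$ for $\delta_q,l_q,M_q$. Let
$\bar F$, $\bar g$ and $\bar\nu$ be the convolutions with $\phi_l$ of $f_q\circ\pi$, $\pi^*g$ and
$\nu_0\circ\pi$. Let $\bar f$ be the restriction of $\bar F$ to $\hat\cM$. We have
$|d\bar f-df_0|+|\bar\nu-\nu_0|\leq K'\delta_0$. For small $\delta_0$ we may thus project $\bar\nu$ on
the normal space of $\bar f$ and orthonormalize it. By Lemma \ref{lem_moll} and $Ml=\delta\leq1$, the
resulting normal frame $(\nu^1,\ldots,\nu^k)$ satisfies:
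$$|\nabla^{(n+1)}\bar f|+|\nabla^{(n)}\nu^a|\leq CMl^{1-n}\qquad\mbox{ for all }\; n\geq1.$$
On the $l$-neighbourhood of $\cM_{q+1}$ in $\R^N$, we put:
$$H^a=\pi^*\langle\nabla^2\bar f,\nu^a\rangle,\qquad
D=(1-\delta_{q+1}^2)\bar g-d\bar F^2+\delta^2g^\perp.$$
As in the previous proof, $D$ is the sum of
$\big((\delta^2-\delta_{q+1}^2)\pi^*g+\pi^*\mathcal{E}_q\big)\ast\phi_l$, of a nonnegative commutator,
and of $\delta^2g^\perp$. Hence (\ref{in}) holds, with $c$ and $C_n$ depending only on $\cM,g,k,n$.
Take $u,w$ from (\ref{out}). Let $T$ be the field tangent to $\bar f$ for which
$\langle T,d\bar f\rangle$ is the restriction to $T\hat\cM$ of the one-form $w$, and define:
$$f_{q+1}=\bar f+\sum_{a=1}^ku^a\nu^a+T\qquad\mbox{ on }\;\cM_{q+1}.$$
By (\ref{out}), we have $|\nabla^{(n)}T|\leq K'\delta^2l^{1-n}$ for $n\leq2$, and
$|u||\nabla\nu^a|\leq K'\delta^2$. On $T\hat\cM$:
\begin{equation*}
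\begin{split}
& \sym\langle d\bar f,d(u^a\nu^a)\rangle=-u^aH^a,\qquad
|\sym\langle d\bar f,dT\rangle-\sym\nabla w|\leq CM|w|\leq K'\delta^3,\\
& \Big|d\Big(\sum_au^a\nu^a+T\Big)^2-du^2\Big|\leq K'\delta^3.
\end{split}
\end{equation*}
Consequently, $\mathcal{E}_{q+1}$ differs by at most $K'\delta^3$ from the restriction of
$\tilde D+(1-\delta_{q+1}^2)(g-\bar g)$, and we obtain:
$$|\mathcal{E}_{q+1}|\leq C\eta\,\delta_{q+1}^2+Cl^2+K'\delta^3,\qquad
|\nabla^2f_{q+1}|\leq CM+C\eta M_{q+1}+K'\delta M.$$
Moreover, $|\nabla^{(n)}(f_{q+1}-f_q)|\leq K'\delta l^{1-n}$ for $n\leq2$. Choosing $\eta$ small, $\tau$
large, and then $\delta_0$ and $l_0$ small, we get (\ref{indII}) at $q+1$.

\bigskip

{\bf 3. (End of proof)} By interpolation, $f_q$ converges in $\cC^{1,\alpha}(\cM,\R^{d+k})$ to an
isometric immersion $\tilde f$, with $\|\tilde f-f_0\|_0\leq K'l_0$ and
$\|d\tilde f-df_0\|_0\leq K'\delta_0$. Suppose that $f_0$ is an embedding. The differential $df_0$ is
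uniformly continuous and almost isometric, and $K'\delta_0$ is small. Hence $\tilde f$ separates
points at distance less than some $\varrho>0$, which depends on $f_0$ but not on $l_0$. The remaining
pairs of points are separated by $f_0$ by a fixed positive amount. They are thus separated by
$\tilde f$ when $l_0$ is small, and $\tilde f$ is an embedding. \qed

\end{document}
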